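\documentclass[12pt, a4paper, reqno]{amsart}

\usepackage{amssymb, amsthm, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\gr{\mathfrak{G}[R]}
\def\Z{\mathbb{Z}}
\def\OO{\mathcal{O}}
\def\FF{\mathcal{F}}
\def\YY{\mathcal{Y}}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[Furstenberg's Problem over Function Fields]{Furstenberg's Measure Problem and the $C^*$-algebras Associated with Function Fields of Characteristic Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The traces on the $C^*$-algebra of the affine group $R\rtimes R^*$ of an integral domain are governed by the $R^*$-invariant measures on the Pontryagin dual of $R$. For rings of algebraic integers, the classification of these measures is the generalized Furstenberg conjecture. We solve the corresponding problem, with no entropy hypothesis, for coordinate rings of affine curves over a countable field of characteristic zero: if the unit rank is at least two, every ergodic measure is a finite average of Haar measures of subgroups. The same holds in every dimension for all sufficiently small principal open subsets of an affine variety. We deduce the list of all extremal traces. For totally irreducible curves, we also find all closed invariant sets and all primitive ideals.
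\end{abstract}
\maketitle

\section{Introduction}\label{introduction}

In 1967, Furstenberg proved that a proper closed subset of the circle which is invariant under multiplication by $2$ and by $3$ is finite \cite{furstenberg}. Berend extended this to tori \cite{berend}. The corresponding statement for measures, that an ergodic invariant measure is either Haar measure or finitely supported, is known as Furstenberg's conjecture. The case of positive entropy is understood through the work of Rudolph \cite{rudolph}, Katok and Spatzier \cite{katok-spatzier}, and Einsiedler and Lindenstrauss \cite{einsiedler-lindenstrauss}. The case of zero entropy is open; see \cite{hochman} for a recent discussion.

The same problem arises for the $C^*$-algebras of rings. In \cite{cuntz-li}, Cuntz and Li attached an algebra $\mathfrak{A}[R]$ to an integral domain $R$ with finite quotients, and Li removed the finiteness condition in \cite{li}. In \cite{boava-exel}, Boava and Exel realized $\mathfrak{A}[R]$ as a partial crossed product and derived its simplicity from the dynamics of affine maps. If only the unitary generators of $\mathfrak{A}[R]$ are kept, one obtains the algebra $\gr=C^*(R\rtimes R^*)$, whose dynamics is much less understood. For a ring of algebraic integers, Cuntz, Deninger and Laca showed that the traces on $\gr$, and on its analogues for the other ideal classes, parametrize the low temperature equilibrium states of the Toeplitz extension of $\mathfrak{A}[R]$ \cite{cuntz-deninger-laca}. Laca and Warren identified the classification of these traces with a generalized Furstenberg conjecture, and used Berend's theorem to describe the primitive ideals \cite{laca-warren}. The conjecture also enters the character theory of solvable groups \cite{levit-vigdorovich}.

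It is natural to ask the same questions for the coordinate ring of an affine curve. Over a finite field, the Frobenius map produces additional invariant sets and measures \cite{kitchens-schmidt}, \cite{einsiedler}. This leaves the curves in characteristic zero.

Our purpose is to settle that case. Let $R$ be the coordinate ring of a geometrically integral affine curve over a countable field $k$ of characteristic zero, and suppose that $R^*/k^\times$ has rank at least two. We prove that every ergodic $R^*$-invariant probability measure on the dual of $R$, or of any finitely generated $R$-module, is the average of the Haar measures over a finite orbit of closed subgroups. The theorem extends to higher dimensions: for every geometrically integral affine variety, with coordinate ring $R$, there is $h\neq0$ such that it holds for all the rings $R[1/hg]$ (Theorem \ref{main} and Corollary \ref{localization}). This gives an explicit list of the extremal traces on the associated $C^*$-algebras (Theorem \ref{traces}). For totally irreducible curves we prove the analogue of Berend's theorem, and we show that extremal traces correspond bijectively to primitive ideals (Theorem \ref{ideals}). For example, on the dual of $\mathbb{Q}[t,t^{-1},(1-t)^{-1}]$, each ergodic measure other than Haar measure, and each proper closed invariant set, lives on finitely many finite-dimensional solenoids.

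Classifications that need no entropy were known for very large groups of multipliers, such as the multiplicative group of an infinite field \cite[Theorem 12.C.3]{bekka-harpe} or a semigroup of integers of polynomial growth \cite{einsiedler-fish}. Here too the constants $k^\times$ form a large group, and a familiar averaging argument uses them to turn invariant measures into random subspaces. That step alone gives no rigidity: the theorem fails in unit rank one, and it fails over infinite fields of positive characteristic (Remark \ref{sharp}). The main point is that the units in a well spread set of positive density span a subspace of finite codimension. Applying this to the intersection of two typical subspaces, we find that a typical subspace is determined by a finite-dimensional piece of itself. The spanning result rests on interpolation along lines parallel to the faces of a polytope. A similar polynomial structure along diagonals was used by Buhovsky, Logunov, Malinnikova and Sodin for discrete harmonic functions \cite{blms}. Our rings have infinite quotients, and the proof does not apply to number rings, for which the conjecture remains open.

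Section \ref{preliminaries} collects the background. In Section \ref{functionfield}, we classify the invariant random subspaces in a function field of one variable. In Section \ref{measures}, we pass to general rings and modules and prove the main theorem. Section \ref{algebra} contains the results on $\gr$.

\section{Preliminaries}\label{preliminaries}

\subsection{The $C^*$-algebra $\gr$ of an Integral Domain}\label{domain}

We fix a countable field $k$ of characteristic zero. The letter $R$ denotes a finitely generated commutative $k$-algebra such that $R\otimes_k\bar k$ is an integral domain, and $R^*$ denotes its group of units. The group $R^*/k^\times$ is free abelian of finite rank \cite{samuel}, called the {\bf unit rank} of $R$. For a group $\Gamma$ of units, we put $\Gamma^m=\{\gamma^m \mid \gamma\in\Gamma\}$, and we write $k[\Gamma]$ for the subalgebra spanned by $\Gamma$ (not the abstract group algebra).

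For a countable $R$-module $M$, let $X_M$ be the Pontryagin dual of the discrete group $M$. The units act on $X_M$ by $(\gamma x)(f)=x(\gamma^{-1}f)$. All measures below are Borel probability measures.

\begin{definition}
We denote by $\gr$ the universal $C^*$-algebra generated by unitaries $u^f$, $f\in R$, and $s_\gamma$, $\gamma\in R^*$, such that
$$s_\gamma s_{\gamma'}=s_{\gamma\gamma'},\qquad u^fu^{f'}=u^{f+f'},\qquad s_\gamma u^f=u^{\gamma f}s_\gamma.$$
\end{definition}

These are the relations of Cuntz and Li, restricted to invertible multipliers. We have $\gr\cong C^*(R\rtimes R^*)\cong C(X_R)\rtimes R^*$.

We need two facts about an action of a countable abelian group $H$ on a compact metrizable space $X$.
\begin{enumerate}[(F1)]
\item \cite[Corollary 2.4]{neshveyev} The extremal tracial states on $C(X)\rtimes H$ correspond bijectively to the pairs $(\mu,\chi)$, where $\mu$ is an ergodic invariant measure and $\chi$ is a character of the $\mu$-almost sure stabilizer $H_\mu$. The trace sends $\varphi\delta_h$ to $\chi(h)\int\varphi\,d\mu$ if $h\in H_\mu$, and to $0$ otherwise.
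\item \cite{archbold-spielberg} If the action is topologically free, every non-zero ideal of $C(X)\rtimes H$ has non-zero intersection with $C(X)$.
\end{enumerate}

\subsection{Random Subspaces}\label{randomsubspaces}

Let $\Sub(M)$ be the set of $k$-subspaces of a countable vector space $M$. It is a closed subset of $\{0,1\}^M$. If $E$ is finite-dimensional, the set $\{V \mid E\subseteq V\}$ is open. When a group acts linearly on $M$, we call a subspace {\bf periodic} if its orbit is finite.

For $V\in\Sub(M)$, let $V^\perp\subseteq X_M$ be its annihilator and let $m_V$ be the Haar measure of $V^\perp$. The Fourier transform of $m_V$ is the characteristic function $1_V$, so $V\mapsto m_V$ is continuous. If $V\subsetneq V'$, then $V'/V$ is infinite and $V'^\perp$ has infinite index in $V^\perp$. Hence
\begin{equation}\label{null}
V\subsetneq V' \quad\Longrightarrow\quad V'^\perp \text{ is $m_V$-null and nowhere dense in } V^\perp.
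\end{equation}
For $x\in X_M$, put $V(x)=\{f\in M \mid x(cf)=1 \text{ for all } c\in k\}$.

\begin{lemma}\label{linearization}
Let $M$ be a countable $R$-module.
\begin{enumerate}[(i)]
\item The closure of $k^\times x$ is $V(x)^\perp$.
\item The map $\nu\mapsto\int m_V\,d\nu(V)$ is an affine bijection from the $R^*$-invariant measures on $\Sub(M)$ onto the $R^*$-invariant measures on $X_M$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orbit $k^\times x$, together with the trivial character, is a subgroup with annihilator $V(x)$. If $x$ is non-trivial, the trivial character is not isolated in $V(x)^\perp$, by \eqref{null}. This gives (i).

The map $x\mapsto V(x)$ is Borel and equivariant. By \eqref{null} and the countability of $M$, we have $V(x)=V$ for $m_V$-almost every $x$. So the map in (ii) is injective. Now let $\mu$ be an invariant measure on $X_M$ and let $f\in M$. The averages of the character $c\mapsto x(cf)$ along a F\o lner sequence of the infinite group $(k,+)$ tend to $1_{V(x)}(f)$. Since $\int x(cf)\,d\mu(x)=\int x(f)\,d\mu(x)$ for $c\neq0$, dominated convergence gives
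$$\int x(f)\,d\mu(x)=\int1_{V(x)}(f)\,d\mu(x).$$
Thus $\mu=\int m_{V(x)}\,d\mu(x)$, which proves surjectivity.
\end{proof}

If $V$ is periodic, with $R^*$-orbit $\{V_1,\dots,V_n\}$, we write
$$\mu_V=\frac1n\sum_{i=1}^nm_{V_i},\qquad Y_V=\bigcup_{i=1}^nV_i^\perp.$$
By the lemma, $\mu_V$ is ergodic and determines the orbit of $V$.

\subsection{Sets of Positive Density}\label{density}

We use Szemer\'edi's theorem \cite{szemeredi} in the following form. Given $n$ and $\delta>0$, there is $Q$ such that any $\delta Q$ or more integers, taken among $Q$ consecutive ones, contain an arithmetic progression of length $n$.

\begin{definition}
A set $G\subseteq\Z^d$ is {\bf $(\delta,\varepsilon)$-spread at scale} $t\in\mathbb{N}$ if $|G\cap W|\geq\delta|W|$ for every cube $W=\xi+([0,\varepsilon t)^d\cap\Z^d)$ with $\xi\in\Z^d$ and $|\xi|\leq2t$.
\end{definition}

\begin{lemma}\label{ergodic}
Let $\Z^d$ act ergodically on a probability space $(\Omega,\nu)$, preserving $\nu$. Let $\nu(E)>\delta$ and $\varepsilon>0$. For almost every $\omega$, the set $G_\omega=\{\gamma \mid \omega\in\gamma E\}$ is $(\delta,\varepsilon)$-spread at all sufficiently large scales.
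\end{lemma}

\begin{proof}
Let $B\subseteq\mathbb{R}^d$ be a box with rational vertices, one of which is the origin. The multiparameter ergodic theorem for bounded functions \cite[Chapter 6]{krengel} gives $t^{-d}|G_\omega\cap tB|\to\nu(E)\operatorname{vol}(B)$ almost surely. By inclusion and exclusion, this holds almost surely for all rational boxes. Choose $\eta<1$ with $\eta\nu(E)>\delta$. There are finitely many rational boxes, of volume at least $\eta\varepsilon^d$, such that every cube $y+[0,\varepsilon)^d$ with $|y|\leq2$ contains one of them. The lemma follows.
\end{proof}

\section{Invariant Random Subspaces in a Function Field}\label{functionfield}

In this section, $k$ is algebraically closed and $K$ is a function field of one variable over $k$. We fix a subgroup $\Gamma\cong\Z^d$ of $K^\times$ such that
\begin{equation}\label{standing}
d\geq2,\qquad \Gamma\cap k=\{1\},\qquad K=k(\Gamma^m)\ \text{ for all } m\geq1.
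\end{equation}
We write $\vec\gamma\in\Z^d$ for the vector corresponding to $\gamma\in\Gamma$, and we use this identification to speak of spread subsets of $\Gamma$.

Let $S$ be the finite set of places $v$ of $K$ which do not vanish identically on $\Gamma$, and let $\OO_S$ be the ring of functions with no poles outside $S$. For $v\in S$ there are a number $\ell_v>0$ and a unit vector $n_v\in\mathbb{R}^d$ with $-v(\gamma)=\ell_v\langle\vec\gamma,n_v\rangle$ for all $\gamma\in\Gamma$. Put
$$\deg_vf=-v(f)/\ell_v,\qquad L_t=\{f\in\OO_S \mid \deg_vf\leq t \text{ for all } v\in S\}.$$
The spaces $L_t$ are finite-dimensional and their union is $\OO_S$. Note that $\deg_v(\gamma f)=\langle\vec\gamma,n_v\rangle+\deg_vf$.

We partition $S$ into {\bf faces}, putting two places in the same face when they have the same vector $n_v$. For a face $e$, let $n_e$ be this vector and let
$$\OO_e=\{f\in K \mid v(f)\geq0 \text{ for all } v\in e\}.$$

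\begin{claim}\label{coordinates}
For each face $e$, there are $a,b\in\Gamma\setminus\{1\}$ such that
\begin{enumerate}[(i)]
\item $v(a)=0$ and $v(b)<0$ for all $v\in e$;
\item no quotient of two distinct values $a(v)$, $v\in e$, is a root of unity;
\item $K=k(a,b^q)$ for all $q\geq1$.
\end{enumerate}
\end{claim}

\begin{proof}
Since $d\geq2$, some $a\neq1$ has $v(a)=0$ for one, and hence every, $v\in e$. Replacing $a$ by a power, we obtain (ii). The extension $K/k(a)$ is finite and separable, so it has finitely many intermediate fields $K'\neq K$. For each of them, the elements of $\Gamma$ with a positive power in $K'$ form a subgroup of rank less than $d$, by \eqref{standing}. Choose $b$ outside these subgroups, with $\langle\vec b,n_e\rangle>0$.
\end{proof}

The next lemma is where characteristic zero is essential.

\begin{lemma}\label{interpolation}
Let $\alpha_1,\dots,\alpha_n\in k^\times$ be such that $\alpha_l/\alpha_{l'}$ is not a root of unity for $l\neq l'$, and let $0<\delta\leq1$. There is a constant $C_0$ with the following property. Let $T$ be a linear operator with $\prod_l(T-\alpha_l)^D=0$, where $D\geq1$. If $N\geq C_0D$ and $I\subseteq\{0,\dots,N-1\}$ has at least $\delta N$ elements, then $\{T^i \mid i\in I\}$ spans $k[T]$.
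\end{lemma}

\begin{proof}
Let $Q$ be given by Szemer\'edi's theorem for $n$ and $\delta/2$, and put $C_0=4nQ^2/\delta$. Cover $\{0,\dots,N-1\}$ by $\lceil N/Q\rceil$ disjoint blocks of length $Q$. Since $N\geq2Q$, at least $\delta N/(4Q)$ of the blocks contain $\delta Q/2$ or more elements of $I$. Hence there is $q$, with $1\leq q\leq Q$, such that
\begin{equation}\label{progression}
i,\ i+q,\ \dots,\ i+(n-1)q\in I
\end{equation}
for at least $\delta N/(4Q^2)\geq nD$ integers $i$.

Suppose that a non-zero linear functional $\lambda$ on $k[T]$ vanishes on $T^i$ for all $i\in I$. After renumbering the $\alpha_l$, we can write
$$\lambda(T^i)=\sum_{l=1}^{n'}p_l(i)\alpha_l^i\qquad(i\geq0),$$
where $1\leq n'\leq n$ and the $p_l$ are non-zero polynomials of degree less than $D$. Consider the polynomial
$$\Delta(z)=\det\bigl(p_l(z+sq)\,\alpha_l^{sq}\bigr)_{0\leq s<n',\ 1\leq l\leq n'}.$$
Its coefficient in degree $\sum_l\deg p_l$ is the product of the leading coefficients of the $p_l$ and the Vandermonde determinant of the distinct elements $\alpha_l^q$. So $\Delta$ is non-zero, of degree less than $nD$. If $i$ satisfies \eqref{progression}, the vector $(\alpha_l^i)_l$ is in the kernel of the matrix at $z=i$. Thus $\Delta$ has at least $nD$ roots, which is impossible.
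\end{proof}

\begin{lemma}\label{local}
Let $e$, $a$, $b$ be as in Claim \ref{coordinates} and let $0<\delta\leq1$. There are positive integers $C$ and $c$ such that, if $J\geq C$ and $H\subseteq\{0,\dots,CJ-1\}\times\{0,\dots,J-1\}$ has at least $\delta CJ^2$ elements, then
$$b^{-c}\OO_e\subseteq\spn\{a^ib^j \mid (i,j)\in H\}+b^{-J}\OO_e.$$
\end{lemma}

\begin{proof}
Denote the right-hand side by $U$. Let $\alpha_1,\dots,\alpha_n$ be the distinct values of $a$ on $e$, and put $w=\max_{v\in e}|v(b)|$ and $r=[K:k(a)]$. Let $C_0$ be given by Lemma \ref{interpolation} for the density $\delta/2$, and let $Q$ be given by Szemer\'edi's theorem for $r$ and $\delta/4$. Take $C\geq\max(2wC_0,Q)$.

Call $j$ \emph{rich} if $(i,j)\in H$ for at least $\delta CJ/2$ values of $i$. For $0\leq j<J$, the element $\prod_l(a-\alpha_l)^{2wJ}$ annihilates $b^j\OO_e/b^{-J}\OO_e$. Applying Lemma \ref{interpolation} to multiplication by $a$ on this space, we get $k[a]b^j\subseteq U$ for every rich $j$.

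At least $\delta J/2$ values of $j$ are rich, and $\{0,\dots,J-1\}$ is covered by at most $2J/Q$ blocks of length $Q$. So there is a progression $j,j+q,\dots,j+(r-1)q$ of rich values, with $1\leq q\leq Q$. Therefore
$$b^jP_q\subseteq U,\qquad\text{where } P_q=\sum_{s=0}^{r-1}k[a]b^{sq}.$$

Let $B$ be the integral closure of $k[a]$ in $K$. It is a Dedekind domain, finite over $k[a]$. The elements $b^{sq}$, $0\leq s<r$, form a basis of $K$ over $k(a)$, so $h_qB\subseteq P_q$ for some non-zero $h_q\in k[a]$ depending only on $q$. The places in $e$ correspond to maximal ideals of $B$. By the Chinese remainder theorem, $\OO_e=B+z\OO_e$ for every non-zero $z\in\OO_e$. Hence
$$U\supseteq b^jh_qB+b^{-J}\OO_e\supseteq b^jh_q\OO_e\supseteq h_q\OO_e.$$
It now suffices to choose $c$ with $b^{-c}\in h_q\OO_e$ for all $q\leq Q$.
\end{proof}

We now remove poles at all the faces simultaneously.

\begin{proposition}\label{spanning}
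Let $F\subseteq\OO_S\setminus\{0\}$ be finite and non-empty, and let $0<\delta\leq1$. There are $\varepsilon>0$ and $t_0$ with the following property. If $U\in\Sub(\OO_S)$, $t\geq t_0$ and the set
$$G=\{\gamma\in\Gamma \mid \gamma F\cap U\neq\emptyset\}$$
is $(\delta,\varepsilon)$-spread at scale $t$, then $L_{t+1}\subseteq L_t+U$.
\end{proposition}

\begin{proof}
Choose $0<\kappa\leq1/4$ with $\langle n_e,n_{e'}\rangle\leq1-4\kappa$ for all distinct faces $e,e'$. Fix a face $e$. Let $a,b$ be as in Claim \ref{coordinates}, and let $C,c$ be given by Lemma \ref{local} for the density $\delta/|F|$. Put $\beta=\langle\vec b,n_e\rangle>0$ and choose $\theta>0$ with $\theta(C|\vec a|+|\vec b|)\leq\kappa$. In particular, $\beta\theta\leq\kappa$. Take $\varepsilon$ so small that $\varepsilon\sqrt d<\beta\theta/4$ for each of the finitely many faces. In what follows, $t$ is large in terms of these data and of $F$, independently of $U$.

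Put $J=\lfloor\theta t\rfloor$. Let $\xi\in\Z^d$ be a point nearest to $(1+\beta\theta/2)tn_e$, and let $W=\xi+([0,\varepsilon t)^d\cap\Z^d)$. Each point of $W$ is within distance $\beta\theta t/4$ of $(1+\beta\theta/2)tn_e$. So, for $\vec\gamma\in W$, $0\leq i<CJ$ and $0\leq j<J$,
\begin{gather}
t+\tfrac14\beta\theta t\leq\langle\vec\gamma,n_e\rangle\leq t+\tfrac34\beta\theta t,\label{depth}\\
|\vec\gamma+i\vec a+j\vec b-tn_e|\leq2\kappa t.\label{near}
\end{gather}
By \eqref{near}, the hypothesis on $G$ applies to all the cubes $W+i\vec a+j\vec b$. Averaging over them, we find $\gamma$ with $\vec\gamma\in W$ such that $\gamma a^ib^j\in G$ for at least $\delta CJ^2$ pairs $(i,j)$. Hence there are $f\in F$ and a set $H$ of at least $\delta CJ^2/|F|$ pairs with $\gamma fa^ib^j\in U$ for $(i,j)\in H$.

Let $h\in L_{t+1}$. For $v\in e$ and large $t$, the inequalities \eqref{depth} give
$$\deg_v(\gamma fb^{-c})\geq t+1,\qquad\deg_v(\gamma fb^{-J})\leq t.$$
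The first of these shows that $h\in\gamma fb^{-c}\OO_e$. By Lemma \ref{local}, there is a linear combination $h_e\in U$ of the elements $\gamma fa^ib^j$, $(i,j)\in H$, with $h-h_e\in\gamma fb^{-J}\OO_e$. Thus $\deg_v(h-h_e)\leq t$ for $v\in e$. For $v\in S\setminus e$, it follows from \eqref{near} that
$$\deg_vh_e\leq(1-2\kappa)t+\deg_vf\leq t.$$
Having done this for every face, we obtain $h-\sum_eh_e\in L_t$.
\end{proof}

For a finite family $\FF$ of subspaces of $\OO_S$ and $V\in\Sub(\OO_S)$, put
$$G_\FF(V)=\{\gamma\in\Gamma \mid \gamma E\subseteq V \text{ for some } E\in\FF\}.$$

\begin{proposition}\label{determination}
Suppose that $\FF$ is non-empty and that $E\cap E'\neq0$ for all $E,E'\in\FF$. There are $\varepsilon>0$ and $t_0$ such that, if $t\geq t_0$ and both $G_\FF(V)$ and $G_\FF(V')$ are $(2/3,\varepsilon)$-spread at all scales $\geq t$, then
$$V\cap L_t\subseteq V'\quad\Longrightarrow\quad V\subseteq V'.$$
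\end{proposition}

\begin{proof}
Let $F$ consist of one non-zero vector from each $E\cap E'$, and take $\varepsilon,t_0$ from Proposition \ref{spanning} with $\delta=1/3$. The set $G_\FF(V)\cap G_\FF(V')$ is $(1/3,\varepsilon)$-spread at all scales $\geq t$, and $\gamma F$ meets $V\cap V'$ for each $\gamma$ in it. By induction on the scale, $\OO_S=L_t+(V\cap V')$. Therefore $V=(V\cap L_t)+(V\cap V')$.
\end{proof}

\begin{theorem}\label{core}
Assume \eqref{standing}.
\begin{enumerate}[(i)]
\item For any $\Gamma$-invariant measure on $\Sub(\OO_S)$, almost every subspace is periodic.
\item If $\YY\subseteq\Sub(\OO_S)$ is closed and $\Gamma$-invariant and $0\notin\YY$, there are finitely many members of $\YY$ such that every member contains one of them.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) By ergodic decomposition, we may assume that the measure $\nu$ is ergodic. We may also assume that it is not concentrated on the zero subspace. Since $\OO_S$ is countable, some $f\neq0$ belongs to $V$ with positive probability. Lemma \ref{ergodic} and Proposition \ref{spanning}, with $F=\{f\}$, show that almost every $V$ has finite codimension. By ergodicity, this codimension is a constant $n$.

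Choose $s$ with $\dim L_s>2n$. Any two subspaces of $L_s$ of codimension at most $n$ have non-zero intersection. Since $k$ is countable, $L_s$ has countably many subspaces. So there is a finite family $\FF$ of subspaces of $L_s$, of codimension at most $n$, with $\nu\{V \mid V\cap L_s\in\FF\}>2/3$. Take $\varepsilon,t_0$ from Proposition \ref{determination}. By Lemma \ref{ergodic}, there is $t\geq t_0$ such that
$$\Omega=\{V \mid G_\FF(V) \text{ is $(2/3,\varepsilon)$-spread at all scales}\geq t\}$$
has positive measure. The map $V\mapsto V\cap L_t$ is injective on $\Omega$, so $\Omega$ is countable. Thus $\nu$ has an atom. Its orbit is finite and, by ergodicity, has full measure.

(ii) Assume that $\YY$ is non-empty. By compactness, a finite set $F$ of non-zero vectors meets every $V\in\YY$. By invariance, so does $\gamma F$ for every $\gamma$. Proposition \ref{spanning} now bounds the codimensions of all $V\in\YY$ by a single number $n$. Choose $s$ with $\dim L_s>2n$. By compactness, there is a finite family $\FF$ of spaces of the form $V\cap L_s$, $V\in\YY$, such that each member of $\YY$ contains one of them. Then $G_\FF(V)=\Gamma$ for all $V\in\YY$. By Proposition \ref{determination}, there is $t$ such that, for each $V\in\YY$,
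$$\{V'\in\YY \mid V\subseteq V'\}=\{V'\in\YY \mid V\cap L_t\subseteq V'\}.$$
These sets are therefore open in $\YY$, and finitely many of them cover it.
\end{proof}

\section{Description of the Invariant Measures}\label{measures}

We return to a ring $R$ as in Section \ref{domain}, of any dimension.

\begin{definition}
Two units $a,b\in R^*$ form a {\bf linked pair} if they are algebraically dependent over $k$ and $a^ib^j\notin k$ for all $(i,j)\neq(0,0)$. We say that $R$ is {\bf admissible} if there is a group $\Lambda\subseteq R^*$, generated by finitely many linked pairs, such that $R=B[1/g]$ for a subring $B$ finite over $k[\Lambda]$ and a non-zero $g\in B$.
\end{definition}

For instance, if $x\notin k$ and both $x$ and $1-x$ are units, they form a linked pair.

Until Theorem \ref{main}, we assume that $k$ is algebraically closed. We begin with some algebra. Let $A=k[z_1^{\pm1},\dots,z_d^{\pm1}]$ be the coordinate ring of the torus $T=(k^\times)^d$, and put $A_m=k[z_1^{\pm m},\dots,z_d^{\pm m}]$. A Zariski closed set $Y\subseteq T$ is {\bf coset-free} if it contains no translate of a subtorus of positive dimension. Its {\bf top components} are its irreducible components of maximal dimension. We call $Y$ {\bf separated} if no torsion point $\zeta\neq1$ of $T$ translates a top component of $Y$ into $Y$.

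\begin{lemma}\label{conductor}
Let $Y\subseteq T$ be the non-empty zero set of an ideal $\mathfrak a\subseteq A$.
\begin{enumerate}[(i)]
\item If $Y$ is coset-free, there is $m_0\geq1$ such that the image of $Y$ under $\pi(z)=z^{m_0}$ is coset-free and separated.
\item If $Y$ is separated, then for each $m\geq1$ there is $h\in A$, not identically zero on any top component of $Y$, such that $hA\subseteq A_m+\mathfrak a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Each top component $Y_i$ has finite stabilizer in $T$, since it is coset-free. So the set $\Sigma$ of the $\zeta\in T$ with $\zeta Y_i=Y_j$ for some $i,j$ is finite. Let $m_0$ be a common multiple of the orders of the torsion elements of $\Sigma$. The top components of $\pi(Y)$ are the $\pi(Y_i)$. Suppose that $\pi(\zeta)$ is torsion and $\pi(\zeta Y_i)=\pi(Y_j)$. Then $\zeta Y_i=\eta Y_j$ for some $\eta\in\ker\pi$. So $\zeta\eta^{-1}$ is a torsion element of $\Sigma$, and $\pi(\zeta)=1$. Thus $\pi(Y)$ is separated. If $\pi(Y)$ contained a coset of positive dimension, an irreducible component of its preimage would be such a coset inside a translate of $Y$.

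(ii) The group of $m$-torsion points acts on $A$ by $p^\zeta(z)=p(\zeta z)$, with ring of invariants $A_m$. For $\zeta\neq1$, the ideal $\{p \mid p^\zeta\in\mathfrak a\}$ has zero set $\zeta Y$, which contains no top component of $Y$. By prime avoidance, some $h$ lies in all these ideals and is not identically zero on any top component. For every $p\in A$ we then have $hp\equiv\sum_\zeta(hp)^\zeta \pmod{\mathfrak a}$, and the sum belongs to $A_m$.
\end{proof}

Let a finitely generated abelian group $\Gamma$ act linearly on $M$. We say that a subspace $V$ is {\bf locally periodic} if, for every $f\in V$, there is $m\geq1$ with $\Gamma^mf\subseteq V$. The next two propositions allow us to choose $m$ independently of $f$.

\begin{proposition}\label{uniform}
Let $M$ be a finitely generated $A$-module with coset-free support. Every locally periodic subspace $V\subseteq M$, for the group generated by $z_1,\dots,z_d$, is periodic.
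\end{proposition}

\begin{proof}
We use induction on the dimension of the support $Y$, starting from the trivial case $M=0$. After replacing $A$ by $A_{m_0}$, we may assume that $Y$ is separated. Choose $f_1,\dots,f_n\in V$ generating the submodule $M'=AV$, and choose $m$ with $A_mf_i\subseteq V$ for all $i$. Let $h$ be given by Lemma \ref{conductor}(ii) for the annihilator of $M$. Then $hM'\subseteq V$. The support of $M'/hM'$ is contained in $Y\cap\{h=0\}$, which is empty or has smaller dimension than $Y$. By induction, $V/hM'$ is periodic, and hence so is $V$.
\end{proof}

A choice of $d$ generators of a group $\Gamma\subseteq R^*$ gives a surjection $A\to k[\Gamma]$. We write $Z_\Gamma\subseteq T$ for the zero set of its kernel. In dimension one, we need not assume that $R$ is finite over $k[\Gamma]$.

\begin{proposition}\label{uniformcurve}
Suppose that $\dim R=1$ and that $Z_\Gamma$ is a coset-free curve. In a finitely generated $R$-module $M$, every locally periodic subspace $V$ is periodic.
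\end{proposition}

\begin{proof}
After replacing $\Gamma$ by $\Gamma^{m_0}$, we may assume that $Z_\Gamma$ is separated. Put $D=k[\Gamma]$. Since $R$ is algebraic and finitely generated over $D$, there is a non-zero $g\in D$ such that $M[1/g]$ is finitely generated over $D[1/g]$. In particular, $M$ has finite rank over $D$.

Choose a maximal $D$-independent family $f_1,\dots,f_n$ in $V$. By local periodicity and Lemma \ref{conductor}(ii), there is a non-zero $h\in D$ with $N=\sum_iDhf_i\subseteq V$. The space $V/N$ lies in the torsion submodule $P$ of $M/N$. The module $P[1/g]$ is finitely generated and torsion, so there is a non-zero $g'\in D$ acting locally nilpotently on $P$. As $D/g'D$ is finite-dimensional, each $\gamma\in\Gamma$ acts on $P$ locally finitely, with finitely many eigenvalues.

Fix $\gamma$, and choose $q\geq1$ such that no quotient of two distinct eigenvalues of $\gamma^q$ is a root of unity. For every $m\geq1$, the map $z\mapsto z^m$ is injective on these eigenvalues and has non-zero derivative at them. Hence, on each finite-dimensional $\gamma$-invariant subspace of $P$, the operators $\gamma^{\pm q}$ are polynomials in $\gamma^{qm}$. If $f\in V$ and $\Gamma^mf\subseteq V$, it follows that $\gamma^{\pm q}f\in V$. So $\gamma^qV=V$. Applying this to the generators of $\Gamma$, we see that $V$ is periodic.
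\end{proof}

\begin{definition}
A finitely generated group $\Lambda\subseteq R^*$ is {\bf rigid} if, for every countable $R$-module $M$ and every $\Lambda$-invariant measure on $\Sub(M)$, almost every subspace is locally periodic for $\Lambda$.
\end{definition}

\begin{proposition}\label{rigid}
\
\begin{enumerate}[(i)]
\item A linked pair generates a rigid group.
\item If $\Lambda$ and $\Lambda'$ are rigid, so is $\Lambda\Lambda'$.
\item If $\Lambda$ is rigid and $g\in R^*$ is integral over $k[\Lambda]$, then the group generated by $\Lambda$ and $g$ is rigid.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $\Lambda$ be generated by a linked pair. Then $Z_\Lambda\subseteq(k^\times)^2$ is an irreducible curve on which no non-trivial monomial is constant, so it is coset-free. By Lemma \ref{conductor}, there is $m_0$ such that $\Gamma=\Lambda^{m_0}$ has the following property: for every $m$, the ring $k[\Gamma^m]$ contains a non-zero ideal of $k[\Gamma]$. Hence $\Gamma$ and $K=k(\Gamma)$ satisfy \eqref{standing}.

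For $f\in M$, consider the continuous $\Gamma$-equivariant map
$$\Sub(M)\longrightarrow\Sub(\OO_S),\qquad V\longmapsto V_f=\{h\in k[\Gamma] \mid hf\in V\}.$$
By Theorem \ref{core}(i), almost surely all the $V_f$ are periodic. If $f\in V$, then $1\in V_f$. So $\Gamma^m\subseteq V_f$ for some $m$, that is, $\Gamma^mf\subseteq V$.

(ii) Put $V^{(m)}=\{f \mid \Lambda^mf\subseteq V\}$. The map $V\mapsto V^{(m)}$ is Borel and commutes with $R^*$. If the law of $V$ is $\Lambda\Lambda'$-invariant, then almost surely $V=\bigcup_mV^{(m)}$ and every $V^{(m)}$ is locally periodic for $\Lambda'$. This proves (ii).

(iii) Let the law of $V$ be invariant under $\Lambda$ and $g$. Fix $m\geq1$ and $f\in M$. The element $g$ is integral over the countable Noetherian ring $D=k[\Lambda^m]$. Hence $P=D[g]f$ is a finitely generated $D$-module, and it has only countably many submodules. For such a submodule $E$, put $\sigma(E)=\{h\in P \mid gh\in E\}$. Since
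$$(g^{-1}V)^{(m)}\cap P=\sigma(V^{(m)}\cap P),$$
the map $\sigma$ preserves the law of $V^{(m)}\cap P$. By Poincar\'e recurrence, each atom $E$ of this law satisfies $\sigma^q(E)=E$ for some $q\geq1$, and so $g^qE\subseteq E$. Thus almost every $V$ with $f\in V^{(m)}$ lies in one of the sets
$$\Omega_q=\{V \mid g^{qi}f\in V^{(m)} \text{ for all } i\geq0\}.$$
For $n\geq0$, the set $g^{-qn}\Omega_q$ is defined by the same condition for all $i\geq-n$. It is contained in $\Omega_q$ and has the same measure. So almost every $V\in\Omega_q$ satisfies $g^{qi}f\in V^{(m)}$ for all $i\in\Z$. There are countably many pairs $(m,f)$, and $V=\bigcup_mV^{(m)}$ almost surely, so (iii) follows.
\end{proof}

We can now prove the main result. The field $k$ is again an arbitrary countable field of characteristic zero.

\begin{theorem}\label{main}
Suppose that $R$ has dimension one and unit rank at least two, or that $R$ is admissible. Let $M$ be a finitely generated $R$-module. Then the ergodic $R^*$-invariant measures on $X_M$ are exactly the measures $\mu_V$, where $V$ is a periodic subspace of $M$.
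\end{theorem}

\begin{proof}
In both cases, $R^*=k^\times\Gamma$ for a group $\Gamma$ generated by finitely many linked pairs, which generate a subgroup $\Lambda$, and by finitely many units integral over $k[\Lambda]$. In dimension one, lift a basis of $R^*/k^\times$; any two of the lifts form a linked pair. If $R=B[1/g]$ is admissible, add to the given linked pairs the unit $g$, and lifts of a basis of $R^*/k^\times$ multiplied by powers of $g$ so as to lie in $B$. In this second case, $M$ is finitely generated over $k[\Gamma]$.

An ergodic measure for which almost all orbits are finite is carried by a single orbit. So, by Lemma \ref{linearization}, it suffices to prove that almost every subspace is periodic for any $\Gamma$-invariant measure on $\Sub(M)$. The map $V\mapsto V\otimes_k\bar k$ is continuous, injective and $\Gamma$-equivariant. Linked pairs, integrality and finite generation are preserved by this extension of scalars. Keeping the same $\Gamma$, we may therefore assume that $k$ is algebraically closed.

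By Proposition \ref{rigid}, almost every subspace is locally periodic for $\Gamma$. In view of Propositions \ref{uniform} and \ref{uniformcurve}, it remains to check that $Z_\Gamma$ is coset-free. If it were not, there would be a $k$-algebra homomorphism $\psi:k[\Gamma]\to k[z^{\pm1}]$ with image not contained in $k$. It sends each unit to a scalar multiple of a power of $z$. The curve defined by a linked pair is coset-free, so $\psi$ sends both members of each of our pairs into $k$. The remaining generators of $\Gamma$ are integral over $k[\Lambda]$, so $\psi$ sends them into $k$ as well. This is a contradiction.
\end{proof}

\begin{corollary}\label{localization}
For every $R$, there is a non-zero $h\in R$ such that the conclusion of Theorem \ref{main} holds for all the rings $R[1/hg]$, with $0\neq g\in R$.
\end{corollary}

\begin{proof}
Choose generators $x_1,\dots,x_n\in R\setminus k$ and put $h=\prod_ix_i(1-x_i)$. The $x_i$ are transcendental over $k$, so $R[1/h]$ is spanned by the group generated by the linked pairs $(x_i,1-x_i)$. Hence $R[1/hg]$ is admissible.
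\end{proof}

For example, the theorem applies to the coordinate ring of the moduli space $M_{0,n+3}$, which is obtained from $k[x_1,\dots,x_n]$ by inverting all the $x_i$, $1-x_i$ and $x_i-x_j$, $i\neq j$.

\begin{remark}\label{sharp}
The hypotheses on the rank and on the characteristic are needed.

(a) Suppose that $R^*=k^\times a^{\Z}$ has unit rank one. The map $\omega\mapsto\spn\{a^i \mid i\in\omega\}$ embeds the full shift $\{0,1\}^{\Z}$ in $\Sub(R)$. By Lemma \ref{linearization}, each non-atomic ergodic measure on the shift gives an ergodic measure on $X_R$ which is not of the form $\mu_V$. In unit rank zero, every subspace is periodic. So, for curves, the conclusion of Theorem \ref{main} holds if and only if the unit rank is different from one.

(b) Let $k$ be a countably infinite field of characteristic $p$. Lemma \ref{linearization} remains valid, with the same proof. Let $R=k[t,t^{-1},(1-t)^{-1}]$ and let $\Gamma$ be generated by $t$ and $1-t$. Put $q=p^2$ and $R_n=k[\Gamma^{q^n}]$, so that $R_n=\bigoplus_{0\leq i<q}t^{iq^n}R_{n+1}$. For $\xi=(\gamma_n\Gamma^{q^n})_n\in\varprojlim\Gamma/\Gamma^{q^n}$, define
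$$V_\xi=\sum_{n\geq0}\gamma_{n+1}t^{q^n}R_{n+1}.$$
The map $\xi\mapsto V_\xi$ is Borel and equivariant, so it carries Haar measure to an ergodic measure. For every $n$,
$$t^{q^n}R_{n+1}\subseteq\gamma_{n+1}^{-1}V_\xi\subseteq R_{n+1}\oplus\bigoplus_{l\leq n}t^{q^l}R_{l+1},$$
and the last space does not contain $t^{2q^n}$. Given $m\geq1$, the congruence $jm\equiv q^n\pmod{q^{n+1}}$ has a solution $j$ when $n$ is large. Hence $t^mV_\xi\neq V_\xi$, and no $V_\xi$ is periodic. This is the same use of the Frobenius map as in \cite{kitchens-schmidt} and \cite{einsiedler}.
\end{remark}

In higher dimensions, some hypothesis is also necessary, since the construction in (a) works for rings of Laurent polynomials. We do not know whether it suffices that $R$ be the coordinate ring of a coset-free subvariety of a torus.

\section{Description of the Traces and Primitive Ideals of $\gr$}\label{algebra}

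Let $V\subseteq R$ be a periodic subspace, with orbit $\{V_1,\dots,V_n\}$, and put
$$H_V=\{\gamma\in R^* \mid (\gamma-1)R\subseteq V\}.$$
This is the group of units congruent to $1$ modulo the largest ideal contained in $V$. It depends only on the orbit of $V$.

\begin{claim}\label{stabilizer}
The group $H_V$ acts trivially on $Y_V$. The action of $R^*/H_V$ on $Y_V$ is topologically free, and it is free $\mu_V$-almost everywhere.
\end{claim}

\begin{proof}
The set of fixed points of $\gamma$ in $V_i^\perp$ is $(V_i+(\gamma-1)R)^\perp$. It is all of $V_i^\perp$ if $\gamma\in H_V$. Otherwise it is null and nowhere dense, by \eqref{null}.
\end{proof}

For a character $\chi$ of $H_V$, define
$$\tau_{V,\chi}(u^fs_\gamma)=\begin{cases}\chi(\gamma)\,\dfrac{|\{i \mid f\in V_i\}|}{n} & \text{if } \gamma\in H_V,\\[2mm] 0 & \text{otherwise.}\end{cases}$$

\begin{theorem}\label{traces}
Let $R$ be as in Theorem \ref{main}. The extremal tracial states on $\gr$ are exactly the $\tau_{V,\chi}$, and each of them determines the orbit of $V$ and the character $\chi$.
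\end{theorem}

\begin{proof}
Combine Theorem \ref{main} and Claim \ref{stabilizer} with (F1).
\end{proof}

To describe the ideals, we impose the analogue of Berend's irreducibility condition.

\begin{definition}
We say that $R$ is {\bf totally irreducible} if it has dimension one and unit rank at least two, and $k[(R^*)^m]$ has finite codimension in $R$ for every $m\geq1$.
\end{definition}

The ring $k[t,t^{-1},(1-t)^{-1}]$ is totally irreducible. Indeed, it is finite over $k[t^{\pm m},(1-t)^{\pm m}]$. The two rings have the same field of fractions, because $(1-\zeta t)^m\neq(1-t)^m$ for each root of unity $\zeta\neq1$. So the quotient is a finitely generated torsion module, and it is finite-dimensional.

\begin{proposition}\label{closedsets}
Let $R$ be totally irreducible.
\begin{enumerate}[(i)]
\item Every non-zero periodic subspace of $R$ contains a non-zero ideal.
\item Every closed $R^*$-invariant set $Y\subseteq X_R$ is a finite union of sets $Y_V$, with $V$ periodic.
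\end{enumerate}
\end{proposition}

\begin{proof}
Write $R^*=k^\times\times\Gamma$. For every $m$, the finite-dimensional $k[\Gamma^m]$-module $R/k[\Gamma^m]$ has non-zero annihilator, so $k[\Gamma^m]$ contains a non-zero ideal of $R$. A periodic subspace is a module over some $k[\Gamma^m]$, which gives (i). It also follows that $\Gamma$ satisfies \eqref{standing} in the field of fractions of $R\otimes_k\bar k$. Moreover, $R\otimes_k\bar k\subseteq\OO_S$, since $R$ is finite over $k[\Gamma]$.

For (ii), we may assume that $Y\neq X_R$. The set $\YY=\{V \mid V^\perp\subseteq Y\}$ is invariant and does not contain $0$. It is closed, since it is defined by the condition $m_V(Y)=1$. Apply Theorem \ref{core}(ii) to its image under $V\mapsto V\otimes_k\bar k$. We find that $\YY$ has finitely many minimal members and that every member contains one of them. The minimal members are permuted by $R^*$, so they are periodic. By Lemma \ref{linearization}(i), $Y$ is the union of their annihilators.
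\end{proof}

Our last theorem summarizes the structure of $\gr$. As in \cite{boava-exel}, topological freeness converts the dynamical information into information on ideals.

\begin{theorem}\label{ideals}
Let $R$ be totally irreducible. The map
$$\tau\longmapsto\{y\in\gr \mid \tau(y^*y)=0\}$$
is a bijection from the extremal tracial states on $\gr$ onto its primitive ideals. Each non-zero primitive ideal contains $\{u^f-1 \mid f\in I\}$ for some non-zero ideal $I$ of $R$.
\end{theorem}

\begin{proof}
Let $J_{V,\chi}$ be the ideal generated by $C_0(X_R\setminus Y_V)$ and the elements $s_\gamma-\chi(\gamma)$, $\gamma\in H_V$. Extend $\chi$ to a character $\tilde\chi$ of $R^*$. Restriction of functions and $s_\gamma\mapsto\tilde\chi(\gamma)\delta_{\gamma H_V}$ define an isomorphism
\begin{equation}\label{quotient}
\gr/J_{V,\chi}\cong C(Y_V)\rtimes(R^*/H_V).
\end{equation}
On this quotient, $\tau_{V,\chi}$ is the canonical conditional expectation followed by integration against $\mu_V$. Both are faithful. So $J_{V,\chi}$ is the ideal associated with $\tau_{V,\chi}$. It is primitive, being the kernel of a factor representation of a separable $C^*$-algebra.

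This ideal determines $Y_V$, and $Y_V$ determines the orbit of $V$. Indeed, by \eqref{null}, a subgroup $V'^\perp$ contained in $Y_V$ lies in one of the $V_i^\perp$, and distinct members of a finite orbit are incomparable. The ideal also determines $\chi$. Hence the map is injective.

Now let $J$ be the kernel of an irreducible representation, and write $J\cap C(X_R)=C_0(X_R\setminus Y)$. The set $Y$ is closed, invariant and non-empty. Since $J$ is prime, $Y$ is not the union of two proper closed invariant subsets. By Proposition \ref{closedsets}, $Y=Y_V$ for a periodic $V$. For $\gamma\in H_V$, the element $s_\gamma$ is central modulo $J$, so it acts as a scalar $\chi(\gamma)$. Thus $J\supseteq J_{V,\chi}$. The image of $J$ in \eqref{quotient} meets $C(Y_V)$ trivially, so it is zero by Claim \ref{stabilizer} and (F2). Therefore $J=J_{V,\chi}$.

Finally, if $V=0$, then $H_V$ is trivial and $J=0$. Otherwise $V$ contains a non-zero ideal $I$, and the functions $u^f-1$, $f\in I$, vanish on $Y_V$.
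\end{proof}

\begin{thebibliography}{99}

\bibitem{archbold-spielberg} R. J. Archbold and J. S. Spielberg, \emph{Topologically free actions and ideals in discrete $C^*$-dynamical systems}, Proc. Edinburgh Math. Soc. {\bf 37} (1994).

\bibitem{bekka-harpe} B. Bekka and P. de la Harpe, \emph{Unitary representations of groups, duals, and characters}, Math. Surveys Monogr. {\bf 250}, Amer. Math. Soc., 2020.

\bibitem{berend} D. Berend, \emph{Multi-invariant sets on tori}, Trans. Amer. Math. Soc. {\bf 280} (1983).

\bibitem{boava-exel} G. Boava and R. Exel, \emph{Partial crossed product description of the $C^*$-algebras associated with integral domains}, Proc. Amer. Math. Soc. {\bf 141} (2013).

\bibitem{blms} L. Buhovsky, A. Logunov, E. Malinnikova and M. Sodin, \emph{A discrete harmonic function bounded on a large portion of $\Z^2$ is constant}, Duke Math. J. {\bf 171} (2022).

\bibitem{cuntz-deninger-laca} J. Cuntz, C. Deninger and M. Laca, \emph{$C^*$-algebras of Toeplitz type associated with algebraic number fields}, Math. Ann. {\bf 355} (2013).

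\bibitem{cuntz-li} J. Cuntz and X. Li, \emph{The regular $C^*$-algebra of an integral domain}, in: Quanta of Maths, Clay Math. Proc. {\bf 11}, Amer. Math. Soc., 2010.

\bibitem{einsiedler} M. Einsiedler, \emph{Invariant subsets and invariant measures for irreducible actions on zero-dimensional groups}, Bull. London Math. Soc. {\bf 36} (2004).

\bibitem{einsiedler-fish} M. Einsiedler and A. Fish, \emph{Rigidity of measures invariant under the action of a multiplicative semigroup of polynomial growth on $\mathbb{T}$}, Ergodic Theory Dynam. Systems {\bf 30} (2010).

\bibitem{einsiedler-lindenstrauss} M. Einsiedler and E. Lindenstrauss, \emph{Rigidity properties for commuting automorphisms on tori and solenoids}, arXiv:2101.11120.

\bibitem{furstenberg} H. Furstenberg, \emph{Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory {\bf 1} (1967).

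\bibitem{hochman} M. Hochman, \emph{Dense times-$b$ orbits from times-$a$ invariant sets and measures, in zero entropy}, arXiv:2609.21481.

\bibitem{katok-spatzier} A. Katok and R. J. Spatzier, \emph{Invariant measures for higher-rank hyperbolic abelian actions}, Ergodic Theory Dynam. Systems {\bf 16} (1996).

\bibitem{kitchens-schmidt} B. Kitchens and K. Schmidt, \emph{Markov subgroups of $(\Z/2\Z)^{\Z^2}$}, Contemp. Math. {\bf 135} (1992).

\bibitem{krengel} U. Krengel, \emph{Ergodic theorems}, de Gruyter, 1985.

\bibitem{laca-warren} M. Laca and J. M. Warren, \emph{Phase transitions on $C^*$-algebras arising from number fields and the generalized Furstenberg conjecture}, arXiv:1801.07802.

\bibitem{levit-vigdorovich} A. Levit and I. Vigdorovich, \emph{Characters of solvable groups, Hilbert--Schmidt stability and dense periodic measures}, arXiv:2206.02268.

\bibitem{li} X. Li, \emph{Ring $C^*$-algebras}, Math. Ann. {\bf 348} (2010).

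\bibitem{neshveyev} S. Neshveyev, \emph{KMS states on the $C^*$-algebras of non-principal groupoids}, J. Operator Theory {\bf 70} (2013).

\bibitem{rudolph} D. J. Rudolph, \emph{$\times2$ and $\times3$ invariant measures and entropy}, Ergodic Theory Dynam. Systems {\bf 10} (1990).

\bibitem{samuel} P. Samuel, \emph{\`A propos du th\'eor\`eme des unit\'es}, Bull. Sci. Math. {\bf 90} (1966).

\bibitem{szemeredi} E. Szemer\'edi, \emph{On sets of integers containing no $k$ elements in arithmetic progression}, Acta Arith. {\bf 27} (1975).

\end{thebibliography}

\end{document}
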